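\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{lemmaA}{Lemma A}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\re}{\mathbb{R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}

\title[Flat segments and Hessian estimates]{Flat segments and interior Hessian estimates in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which elliptic equations $F(D^2u)=0$ in two variables have interior Hessian estimates. No concavity, uniform ellipticity or Jacobi inequality is assumed. Unless the equation is $u_{ee}=\mathrm{const}$, every continuous viscosity solution is locally Lipschitz and twice differentiable almost everywhere, and its Hessian can blow up only on straight segments that run to the boundary. When $F$ depends only on the eigenvalues, Hessian estimates hold if and only if one explicit integral diverges. For the special Lagrangian equation with nonzero phase, the divergence is logarithmic.
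\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq}
F(D^2u)=0\qquad\text{in a domain of }\re^2 .
\end{equation}
Here $F$ is a continuous function on symmetric $2\times2$ matrices whose zero set $\Sigma$ is nonempty. We call $F$ \emph{elliptic} if $F(M)<F(N)$ whenever $N-M$ is positive definite. This allows very degenerate equations. We call $F$ \emph{locally uniformly elliptic} if it is uniformly elliptic on each bounded set of matrices. A \emph{solution} always means a continuous viscosity solution. The model case is the special Lagrangian equation
\begin{equation}\label{slag}
\arctan\lambda_1+\arctan\lambda_2=\Theta ,
\end{equation}
where $\lambda_1\ge\lambda_2$ are the eigenvalues of $D^2u$.

Write $M[\xi]=\langle M\xi,\xi\rangle$. For a unit vector $e$, set
\[
a_-(e)=\inf_{M\in\Sigma}M[e],\qquad a_+(e)=\sup_{M\in\Sigma}M[e].
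\]
These may be infinite. If $a_-(e)=a_+(e)$ for some $e$, then \eqref{eq} reads $u_{ee}=\mathrm{const}$, and we call it \emph{one-dimensional}. A segment with direction $e$ is \emph{flat} for $u$ if the restriction of $u$ to it has constant second derivative, equal to $a_-(e)$ or to $a_+(e)$.

Suppose that $F$ depends only on the eigenvalues. For each $s\ge0$ there is exactly one pair $(\lambda_1(s),\lambda_2(s))$ that satisfies the equation and has $\lambda_1-\lambda_2=s$. The function $\lambda_1$ is nondecreasing with limit $a_+$, and $\lambda_2$ is nonincreasing with limit $a_-$. At most one of these limits is finite. Let
\[
\tau(s)=\min\{\lambda_2(s)-a_-,\ a_+-\lambda_1(s)\}\in[0,\infty]
\]
be the distance from the eigenvalue curve to its horizontal or vertical asymptote. Thus $\tau\equiv\infty$ if there is no such asymptote.

The first theorem classifies these equations.

\begin{theorem}\label{thm1}
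Let $F$ be elliptic and depend only on the eigenvalues.
\begin{enumerate}
\item[(a)] If
\begin{equation}\label{test}
\int_1^\infty\sqrt{\frac{\tau(s)}{s}}\,ds=\infty ,
\end{equation}
then every solution of \eqref{eq} is locally $C^{1,1}$, and bounded solutions in $B_R$ satisfy
\[
\|D^2u\|_{L^\infty(B_{R/4})}\le C\big(F,\,R^{-2}\osc_{B_R}u\big).
\]
If $F$ is locally uniformly elliptic, all solutions are locally $C^{2,\alpha}$.
\item[(b)] If the integral converges, some Lipschitz solution fails to be differentiable along a segment. If $F$ is locally uniformly elliptic, then even $C^2$ solutions have no interior Hessian estimate in terms of their $C^1$ norm.
\end{enumerate}
\end{theorem}

It rests on a description of singularities that needs no symmetry.

\begin{theorem}\label{thm2}
Let $F$ be elliptic and not one-dimensional, and let $u$ solve \eqref{eq} in $B_1$. Then $u$ is locally Lipschitz and twice differentiable almost everywhere. For each $x_0\in B_1$, either $u$ is $C^{1,1}$ near $x_0$, or a flat segment runs from $x_0$ to $\partial B_1$.

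If $F$ is locally uniformly elliptic, the set of points near which $u$ is not $C^2$ is exactly the union of the flat segments that reach $\partial B_1$. This set has measure zero.
\end{theorem}

\begin{theorem}\label{thm3}
For every elliptic $F$ the following are equivalent.
\begin{enumerate}
\item[(i)] All solutions are $C^1$.
\item[(ii)] No solution has a flat segment.
\item[(iii)] For each $L$ there is $C$ such that $\|D^2u\|_{L^\infty(B_{1/2})}\le C$ for all solutions in $B_1$ with Lipschitz constant at most $L$.
\item[(iv)] All solutions are locally $C^{1,1}$.
\end{enumerate}
If $F$ is locally uniformly elliptic, it is enough to require {\rm(iii)} for $C^2$ solutions.
\end{theorem}

\begin{remark}
Condition (ii) is automatic if $a_\pm\equiv\pm\infty$, however fast the ellipticity degenerates at infinity. Proposition \ref{area} gives an explicit sufficient condition for the remaining $F$, which is also necessary when $F$ depends only on $u_{11}$ and $u_{22}$. For completely general $F$ we have no formula equivalent to (ii).
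\end{remark}

\begin{remark}
For \eqref{slag} at the critical phase $\Theta=0$ we have $\tau\equiv\infty$. For $0<|\Theta|<\pi$ we have $\tau(\tau+s)=\csc^2\Theta$, so the integral in \eqref{test} diverges like a logarithm. If $\arctan$ is replaced by $\tanh$, every value $0<|\Theta|<2$ admits solutions that are not $C^1$. The convex solutions of $\lambda_1^k\lambda_2=1$, $k>0$, are all regular exactly when $k\le1$. If $\tau(s)\sim s^{-1}(\log s)^{-\beta}$, regularity holds exactly when $\beta\le2$.
\end{remark}

\begin{remark}
Let $F$ be as in Theorem \ref{thm1}(a) and locally uniformly elliptic. Then the Dirichlet problem in a disc has a classical solution for all continuous boundary data. By scaling, entire solutions of quadratic growth are quadratic polynomials.
\end{remark}

Nirenberg \cite{N} proved interior $C^{2,\alpha}$ estimates for uniformly elliptic equations in the plane; see Chu \cite{Chu} for a recent extension. Without uniform ellipticity, interior Hessian bounds have been obtained for particular families of equations. For the Monge--Amp\`ere equation they are due to Heinz \cite{H}, after Alexandrov's theorem on strict convexity \cite{A}. Liu \cite{Liu} gave a proof by the partial Legendre transform. Warren--Yuan \cite{WY} found explicit estimates for \eqref{slag} with any constant phase, and Ji--Liang \cite{JL} treat $\sigma_2/\sigma_1$. Our starting point is the work of Bhattacharya--Shankar--Wall \cite{BSW}, who allow a $C^2$ phase $\Theta(x)$ to cross zero, provided that $D\Theta$ vanishes where $\Theta$ does. They combine a degenerate Jacobi inequality, a doubling argument and an Alexandrov-type theorem.

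These arguments depend on the algebra of the equation at hand, and we ask what is really responsible for the estimate. Theorems \ref{thm1}--\ref{thm3} answer this for equations with no dependence on $x$. We do not treat variable right-hand sides, so our results do not contain the theorem of \cite{BSW}.

The results are special to the plane. In dimension three the special Lagrangian equation has isolated singularities \cite{NV,WaY} and compact creases \cite{MS}, and it has no gradient estimate in terms of the oscillation \cite{FLW}.

The main obstacle is that a general $F$ has no Jacobi inequality, not even a degenerate one. We count zeros instead. The second-order Taylor polynomial of a smooth solution is again a solution, and the two must agree at six points of every circle or rectangle around the base point. This kind of argument goes back to Rad\'o \cite{R}, and Finn--Osserman \cite{FO} used it for curvature estimates on minimal graphs. It does not involve the ellipticity constants. When the Hessian is very large, a gradient bound leaves room for only four zeros, unless the solution is nearly flat along a segment.

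The gradient bound comes from the two-point method of Ishii--Lions \cite{IL}; see \cite{LW} for a recent two-point argument for the special Lagrangian equation. In the plane the method turns out to need no structure beyond ellipticity. Finally, a partial Legendre transform turns a flat segment into a dead core, and \eqref{test} becomes the condition in V\'azquez's strong maximum principle \cite{V}. The passage from a flat subsolution to a singular solution follows Urbas \cite{U}.

\subsection*{Organization}
Section \ref{sec_prel} fixes a normalization and an approximation scheme. Section \ref{sec_zeros} shows that Hessian blow-up produces a flat segment, and Section \ref{sec_flat} decides when such segments exist. Section \ref{sec_alex} contains the gradient estimate and the Alexandrov-type theorem. The main theorems are proved in Section \ref{sec_main}. An ordinary differential equation used for the barriers is solved in the Appendix.

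\section{Preliminaries}\label{sec_prel}

For each $M$ there is a unique $t$ with $M-tI\in\Sigma$. This $t$ is a nondecreasing function of $M$ with the same sign as $F(M)$, so it defines the same subsolutions and supersolutions. We may also subtract a quadratic solution from $u$, which does not change the flat segments. Thus we may assume that $F$ is \emph{normalized}:
\begin{equation}\label{norm}
F\text{ is nondecreasing},\qquad F(M+tI)=F(M)+t,\qquad F(0)=0 .
\end{equation}
A normalized $F$ is $1$-Lipschitz in the operator norm. The \emph{reflection} $u\mapsto-u$, $F(M)\mapsto-F(-M)$ exchanges the roles of $a_-$ and $a_+$.

We use three standard facts.
\begin{enumerate}
\item[(P1)] In a disc, an upper semicontinuous subsolution lies below a lower semicontinuous supersolution if it does so on the boundary. The Dirichlet problem with continuous data has a unique solution, continuous up to the boundary. See \cite{HL}.
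\item[(P2)] Solutions of uniformly elliptic equations \eqref{eq} are locally $C^{2,\alpha}$, and smooth if $F$ is smooth; see \cite{N} and \cite[Chapter 4]{FR}. Hence $C^{1,1}$ solutions of locally uniformly elliptic equations are locally $C^{2,\alpha}$, since $F$ can be modified outside a bounded set.
\item[(P3)] If $a_-(e)$ is finite and $u$ is a continuous subsolution, then $u-\frac12a_-(e)\langle x,e\rangle^2$ is convex along every segment with direction $e$.
\end{enumerate}
For (P3), note that every test function $\phi$ touching $u$ from above has $\phi_{ee}\ge a_-(e)$. This inequality restricts to a line by adding large multiples of the squared distance to the line.

For normalized $F$ and standard mollifiers $\eta_k$ on the space of matrices, set
\[
F_k(M)=\Big(1-\frac1k\Big)\big(F*\eta_k(M)-F*\eta_k(0)\big)+\frac{\tr M}{2k}.
\]
These operators are smooth, normalized and uniformly elliptic. They converge to $F$ locally uniformly.

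\begin{lemma}\label{approx}
Let $u\in C(\overline{B_r})$ solve \eqref{eq}, with $F$ normalized. Let $v_k$ solve $F_k(D^2v_k)=0$ in $B_r$ with $v_k=u$ on $\partial B_r$. Then $v_k$ is smooth in $B_r$, and $v_k\to u$ uniformly.
\end{lemma}

\begin{proof}
Smoothness is (P2). Given $z\in\partial B_r$ and $\varepsilon>0$, the affine functions $u(z)\pm(\varepsilon+C\langle z,z-x\rangle)$ bound $u$ on $\partial B_r$ when $C$ is large. They therefore bound every $v_k$. So the upper and lower half-relaxed limits of $v_k$ equal $u$ on $\partial B_r$. They are a subsolution and a supersolution of \eqref{eq} \cite[Section 6]{CIL}, and (P1) shows that both equal $u$.
\end{proof}

\section{Counting zeros}\label{sec_zeros}

\begin{lemma}\label{six}
Let $D$ be a disc or a rectangle, and let $v\in C^\infty(D)\cap C(\overline D)$ solve $F_k(D^2v)=0$. Let $q$ be the second-order Taylor polynomial of $v$ at $x_0\in D$. Then $v-q$ has at least six zeros on $\partial D$.
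\end{lemma}

\begin{proof}
Since $F_k(D^2q)=0$, the function $w=v-q$ solves a uniformly elliptic equation $a^{ij}w_{ij}=0$ with smooth coefficients. We may assume $w\not\equiv0$. By the Hartman--Wintner theorem \cite{HW}, the Taylor expansion of $w$ at $x_0$ begins with a nonzero homogeneous polynomial, which is harmonic after a linear change of variables. Its degree $d$ is at least three. So there are $2d\ge6$ short rays from $x_0$ on which $w$ has alternating signs.

By the maximum principle, each ray continues to a simple path ending on $\partial D$ along which $w$ keeps its strict sign. Paths of opposite sign meet only at $x_0$. If two paths of the same sign met elsewhere, they would enclose a ray of the opposite sign, contrary to the maximum principle. Hence the paths are disjoint away from $x_0$, and their endpoints have the same cyclic order as the rays. So $w$ changes sign at least six times on $\partial D$.
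\end{proof}

The next proposition takes the place of the Jacobi and doubling inequalities.

\begin{proposition}\label{blowup}
Let $k_j\to\infty$, and let $v_j$ be smooth solutions of $F_{k_j}(D^2v_j)=0$ in $B_r$. Assume that they are locally uniformly Lipschitz and converge locally uniformly to $u$. If $x_j\to x_0\in B_r$ and $|D^2v_j(x_j)|\to\infty$, then $u$ has a flat segment from $x_0$ to $\partial B_r$.
\end{proposition}

\begin{proof}
The limit $u$ solves \eqref{eq}. For each $j$, choose orthonormal coordinates $(y_1,y_2)$ centered at $x_j$ in which $D^2v_j(x_j)=\operatorname{diag}(s_j,t_j)$ and $|s_j|\ge|t_j|$. Let $e_j$ be the direction of the $y_2$-axis. Let $g_j$ be $v_j$ minus its tangent plane at $x_j$, and put
\[
Q_j=\tfrac12(s_jy_1^2+t_jy_2^2),\qquad w_j=g_j-Q_j .
\]
On each compact subdisc of $B_r$ we have $|Dg_j|\le L$, with $L>0$ independent of $j$.

\textbf{Step 1. The sequence $t_j$ is bounded.}
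Fix a small $\rho>0$, and suppose that $|t_j|>3L/\rho$. On the circle $|y|=\rho$, let a prime denote the derivative in the angle. Then $|g_j|,|g_j'|\le L\rho$, while
\[
4Q_j^2+(Q_j')^2=\rho^2|DQ_j|^2\ge t_j^2\rho^4>9L^2\rho^2 .
\]
All zeros of $w_j$ on the circle lie in the set $\{|Q_j|\le L\rho\}$, where $|Q_j'|>2L\rho$. Each component of this set is an arc on which $Q_j$ runs monotonically between $-L\rho$ and $L\rho$. It therefore contains a zero of $Q_j$, so there are at most four such arcs. The function $w_j$ is strictly monotone on each of them. This contradicts Lemma \ref{six}.

Pass to a subsequence and reflect if necessary. We may then assume
\[
s_j\to+\infty,\qquad t_j\to t,\qquad e_j\to e,\qquad Dv_j(x_j)\to p .
\]

\textbf{Step 2. The limit is quadratic on half of a chord.}
On the chord of $B_r$ through $x_0$ with direction $e$, set
\[
h(\theta)=u(x_0+\theta e)-u(x_0)-\theta\langle p,e\rangle-\tfrac12t\theta^2 .
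\]
Suppose that $h(\theta_-)\ne0$ and $h(\theta_+)\ne0$ for some $\theta_-<0<\theta_+$. For small $\rho$ and large $j$, the rectangles
\[
\{|y_1|<\rho,\ \theta_-<y_2<\theta_+\}
\]
lie in a fixed compact subdisc. We count the zeros of $w_j$ on their sides.

On the sides $|y_1|=\rho$ we have $w_j\to-\infty$. On the part of the side $y_2=\theta_\pm$ where $|y_1|\le L/s_j$, we have $s_jy_1^2\le L^2/s_j$. So $w_j\to h(\theta_\pm)\ne0$ uniformly there. On each of the two remaining parts of that side, $\partial_1w_j=\partial_1g_j-s_jy_1$ does not vanish. Thus $w_j$ has at most four zeros on the boundary for large $j$, again contradicting Lemma \ref{six}. Hence $h$ vanishes identically on one half of the chord.

\textbf{Step 3. This half is flat.}
Suppose that $M\in\Sigma$ and $M[e]<t$. Since $s_j\to+\infty$, we have $M+\delta I\le D^2v_j(x_j)$ for some $\delta>0$ and all large $j$. Then $F_{k_j}(M)+\delta\le0$, which contradicts $F_{k_j}(M)\to0$. So $t\le a_-(e)$. The reverse inequality follows from (P3) and Step 2.
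\end{proof}

The same count gives a global estimate with an absolute constant. It is a second-order analogue of Rad\'o's three-point argument \cite{R}. For the homogeneous Monge--Amp\`ere equation, compare \cite{CNS}.

\begin{proposition}\label{global}
Let $F$ be normalized, and let $u$ solve \eqref{eq} in $B_1$ with boundary values $\phi\in C^4(\partial B_1)$. Then $\|D^2u\|_{L^\infty(B_1)}\le C\|\phi\|_{C^4}$, with $C$ independent of $F$.
\end{proposition}

\begin{proof}
There is $C_0$ such that $T-\phi$ has at most four zeros whenever $T$ is a trigonometric polynomial of degree at most two and $\|T\|_{L^\infty}>C_0\|\phi\|_{C^4}$. Otherwise, after scaling, functions with five zeros would converge in $C^4$ to a nonzero such $T$. By Rolle's theorem $T$ would have five zeros counted with multiplicity, which is impossible.

Let $v_k$ be as in Lemma \ref{approx}, and let $q$ be its second-order Taylor polynomial at any point. Lemma \ref{six} gives $\|q\|_{L^\infty(\partial B_1)}\le C_0\|\phi\|_{C^4}$. If $\lambda_1\ge\lambda_2$ are the eigenvalues of $D^2q$, the second Fourier mode of $q$ on $\partial B_1$ has amplitude $(\lambda_1-\lambda_2)/4$. By \eqref{norm}, $\lambda_1\ge0\ge\lambda_2$. So $|D^2v_k|\le C\|\phi\|_{C^4}$ in $B_1$, and we let $k\to\infty$.
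\end{proof}

\section{Existence of flat segments}\label{sec_flat}

In this section we do not require $F(0)=0$.

\begin{lemma}\label{subsol}
Let $\underline u$ be a continuous subsolution whose second derivative along a segment with direction $e$ equals $a_-(e)$. Let $D$ be a small disc with a diameter on that segment. Then there is a solution $v\ge\underline u$ in $D$ that equals $\underline u$ on this diameter.
\end{lemma}

\begin{proof}
Let $v$ be the solution with $v=\underline u$ on $\partial D$. Then $v\ge\underline u$ by (P1). On the diameter, $v-\underline u$ is convex by (P3) and vanishes at both ends. So it vanishes identically there.
\end{proof}

We shall use the partial Legendre transform. Let $\varphi(p,x_2)$ be $C^2$ with $\varphi_{pp}>0$, and define $w(x_1,x_2)=px_1-\varphi(p,x_2)$, where $x_1=\varphi_p(p,x_2)$. Then $Dw=(p,-\varphi_2)$, and differentiation gives
\begin{equation}\label{legendre}
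D^2w[\xi]=\frac{(\xi_1-\varphi_{p2}\xi_2)^2}{\varphi_{pp}}-\varphi_{22}\,\xi_2^2 .
\end{equation}

\begin{proposition}\label{sharp}
Let $F$ be elliptic and depend only on the eigenvalues. If \eqref{test} holds, no solution has a flat segment. Otherwise, some solution fails to be differentiable along a segment.
\end{proposition}

\begin{proof}
If $\tau\equiv\infty$ there is nothing to prove. In the remaining case we reflect and subtract a multiple of $|x|^2$ to arrange $a_-=0$. The equation becomes
\[
\lambda_2=\tau(\lambda_1-\lambda_2),
\]
where $\tau$ is continuous, nonincreasing and tends to zero. The inequality $F\ge0$ is equivalent to $\lambda_2\ge\tau(\lambda_1-\lambda_2)$. Solutions are convex by (P3), and a segment is flat when $u$ is affine on it.

\textbf{Case 1. The integral diverges.}
Then $\tau>0$. Suppose that a solution $u$ has a flat segment. Subtract a supporting plane at its midpoint, rotate, and rescale quadratically. We obtain a convex solution near $[-1,1]^2$, with some Lipschitz constant $L$, such that $u\ge0$ and $u(0,x_2)=0$. Set
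\[
u^*(p,x_2)=\max_{|x_1|\le1}\big(px_1-u(x_1,x_2)\big).
\]
This function is continuous, and it is concave in $x_2$ because $u$ is convex. Moreover
\[
u^*\ge0,\qquad u^*(0,0)=0,\qquad u^*(L+1,x_2)\ge1 .
\]

Apply Lemma A to $\tilde\tau(s)=\frac14\big(1+\frac1{1+s}\big)\tau(s)$ with $c_1=5$ and $c_2=4$. Here $p_*=-\infty$. After a translation in $p$, we obtain $H$ on $[-1,L+1]$ with
\begin{equation}\label{H1}
0<H,H',H''\le\tfrac14,\qquad \tau(5/H'')>4H .
\end{equation}
On the rectangle $[-1,L+1]\times[-1,1]$, consider
\[
\varphi(p,x_2)=\big(H(p)-H(-1)\big)(1-x_2^2)^2 .
\]
The function $u^*-\varphi$ is nonnegative on the boundary and negative at $(0,0)$. So it has a minimum $-c$ at an interior point $(\bar p,\bar x_2)$. Concavity of $u^*$ in $x_2$ forces $\varphi_{22}\le0$ there, that is, $\bar x_2^2\le1/3$. Hence at this point
\begin{equation}\label{phibounds}
\varphi_{pp}\ge\tfrac49H'',\qquad 0\le-\varphi_{22}\le4H,\qquad |\varphi_{p2}|\le1 .
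\end{equation}

Put $\bar x_1=\varphi_p(\bar p,\bar x_2)\in(0,1)$, and let $w$ be the partial Legendre transform of $\varphi$ near $\bar x$. For $0<x_1<1$, the slopes of the convex function $u(\cdot,x_2)$ lie in $[0,L]$. So near $\bar x$,
\[
u(x)=\max_{0\le p\le L}\big(px_1-u^*(p,x_2)\big)\le\max_{-1\le p\le L+1}\big(px_1-\varphi(p,x_2)\big)+c=w(x)+c .
\]
Equality holds at $\bar x$, because $u(\bar x)\ge\bar p\bar x_1-u^*(\bar p,\bar x_2)=w(\bar x)+c$. Thus $w+c$ touches $u$ from above. By \eqref{legendre} and \eqref{phibounds}, the eigenvalues of $D^2w(\bar x)$ satisfy
\[
0\le\lambda_2\le4H,\qquad \lambda_1\le\frac{9}{2H''}+4H\le\frac5{H''}.
\]
The subsolution inequality gives $4H\ge\lambda_2\ge\tau(\lambda_1-\lambda_2)\ge\tau(5/H'')$. This contradicts \eqref{H1}.

\textbf{Case 2. The integral converges.}
Apply Lemma A to $\tilde\tau(s)=\tau(s)+(1+s)^{-2}$ with $c_1=\frac12$ and $c_2=1$. Now $p_*$ is finite, and we take $p_*=0$. On some interval $(0,p_1]$ we have
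\[
0<H,H',H''\le\tfrac14,\qquad \tau\big(1/(2H'')\big)<H ,
\]
and $H(0)=H'(0)=0$. Let $w$ be the partial Legendre transform of $\varphi=H(p)(1-x_2^2)$ on
\[
\{0<x_1<\tfrac34H'(p_1),\ |x_2|<\tfrac12\}.
\]
Then $w=(pH'-H)(1-x_2^2)$ is nonnegative and tends to zero as $x_1\to0$. By \eqref{legendre}, $D^2w$ is positive definite, with
\[
\det D^2w=\frac{2H}{\varphi_{pp}},\qquad \tr D^2w\le\frac2{\varphi_{pp}},\qquad \lambda_1\ge\frac1{H''},\qquad\lambda_2\le2H .
\]
It follows that $\lambda_2\ge H$ and $\lambda_1-\lambda_2\ge1/(2H'')$. Therefore $\lambda_2>\tau(\lambda_1-\lambda_2)$.

The function $\underline u=|x_1|+w(|x_1|,x_2)$ is a classical subsolution for $x_1\ne0$. It cannot be touched from above on $\{x_1=0\}$, where it vanishes. So it is a viscosity subsolution. Lemma \ref{subsol} gives a solution $v\ge|x_1|$ that vanishes on $\{x_1=0\}$, and $v$ is not differentiable there.
\end{proof}

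Without rotational symmetry we have the following test. Let $a_-(e)$ be finite, and let $\nu$ be a unit vector orthogonal to $e$. For $b,t>0$, set
\[
\sigma_b(t)=\inf\big\{M[\nu]:\ F(M)\ge0,\ |\langle Me,\nu\rangle|\le b,\ M[e]\le a_-(e)+t\big\}.
\]
This is a nonincreasing function of $t$ with values in $[-\infty,\infty]$.

\begin{proposition}\label{area}
Suppose that $\int_0^1\max\{\sigma_b,0\}\,dt=\infty$ for all $b>0$ and all $e$ with $a_-(e)$ finite, and that the same holds for the reflected equation. Then the equation is not one-dimensional, and no locally Lipschitz solution has a flat segment. If $F$ depends only on $u_{11}$ and $u_{22}$ and this hypothesis fails, some solution has a flat segment.
\end{proposition}

\begin{proof}
For a one-dimensional equation, $\sigma_b\equiv-\infty$ in the distinguished direction. Now suppose that a locally Lipschitz solution has a flat segment. After the same kind of reductions as above, we have $e=e_2$, $a_-(e)=0$ and $|u|\le L|x_1|$ on $[-1,1]^2$, with $L>0$.

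Choose $\delta\in(0,1)$ with $\sigma_{6L}(6L\delta)>0$. By hypothesis there is a function $g\in C^2([0,\delta])$, with $g''$ compactly supported in $(0,\delta/2)$, such that
\[
g(0)=0,\qquad g'(0)=-2L,\qquad 0\le g''(x_1)<\sigma_{6L}(6Lx_1),\qquad \int_0^\delta g''\ge6L .
\]
Then $g(x_1)\ge-2Lx_1$ and $g(\delta)\ge L\delta$. So $\phi=3Lx_1x_2^2+g(x_1)$ lies above $u$ on the boundary of $[0,\delta]\times[-1,1]$. Inside, $F(D^2\phi)<0$ by the definition of $\sigma_{6L}$. Hence $u\le\phi$. This gives $u(x_1,0)\le-2Lx_1$ for small $x_1>0$, a contradiction.

If $F$ depends only on the diagonal entries, then $a_\pm$ can be finite only in the coordinate directions, and $\sigma_b=\sigma$ does not depend on $b$. Suppose that $e=e_2$, $a_-(e)=0$ and the integral converges. Choose $g$ with $g(0)=g'(0)=0$ and with $g''(x_1)>\max\{\sigma(2x_1),0\}$ continuous and integrable on $(0,\frac12)$. Then $|x_1|(1+x_2^2)+g(|x_1|)$ is a subsolution, and Lemma \ref{subsol} applies.
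\end{proof}

\section{Alexandrov-type theorem}\label{sec_alex}

\begin{theorem}\label{alex}
Let $F$ be elliptic and not one-dimensional. Then every solution $u$ of \eqref{eq} is locally Lipschitz, and $D^2u$ is a locally finite measure. For almost every $x_0$ there is a quadratic polynomial $q$ with
\[
\sup_{B_r(x_0)}|u-q|=o(r^2).
\]
\end{theorem}

The exception is necessary, since every continuous function of $x_1$ solves $u_{22}=0$. In this section $F$ is normalized. The function $a_+-a_-$ is lower semicontinuous on the unit circle, so
\[
W:=\min_{|e|=1}\big(a_+(e)-a_-(e)\big)\in(0,\infty].
\]

\subsection{Gradient estimate}
Let $G_k$ be normalized operators that converge locally uniformly to $F$. We need the cases $G_k=F_k$ and $G_k=F$.

\begin{lemma}\label{matrix}
For $0<\varepsilon<W$ there is $K$ with the following property. If $k\ge K$, there are no symmetric matrices $A,B$ and unit vector $\nu$ such that $G_k(A)\ge-\varepsilon$, $G_k(B)\le0$ and
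\begin{equation}\label{AB}
A[\xi]-B[\xi+\alpha\nu]\le-K\alpha^2\qquad\text{for all }\xi\in\re^2,\ \alpha\in\re .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that such data exist along a sequence $K\to\infty$. We omit the index. Taking $\xi=-\nu$ and $\alpha=1$ gives $A[\nu]\le-K$. So a unit vector $e$ with $\langle Ae,\nu\rangle=0$ is linearly independent of $\nu$. Put $t=A[e]$. For $z=\alpha\nu+\beta e$, the choice of $e$ and \eqref{AB} with $\xi=\beta e$ give
\begin{equation}\label{AB2}
A[z]\le t\beta^2-K\alpha^2,\qquad B[z]\ge t\beta^2+K\alpha^2 .
\end{equation}
Since $B$ is not positive definite, $t\le0$. Since $|z|^2\le2(\alpha^2+\beta^2)$, we get $A\le-\frac12\min\{K,|t|\}I$. Hence $|t|\le2\varepsilon$ for large $K$. Along a subsequence, $t\to\bar t$ and $e\to\bar e$.

For any fixed matrix $N$,
\[
\big|N[z]-N[e]\beta^2\big|\le|N|\,(2|\alpha\beta|+\alpha^2).
\]
So \eqref{AB2} shows that, for large $K$, we have $N\le B$ if $N[\bar e]<\bar t$, and $N\ge A$ if $N[\bar e]>\bar t$.

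Let $M\in\Sigma$. If $M[\bar e]<\bar t$, take $N=M+\delta I$ with $\delta>0$ small. This gives $G_k(M)\le-\delta$. If $M[\bar e]>\bar t+\varepsilon$, take $N=M-(\varepsilon+\delta)I$. This gives $G_k(M)\ge\delta$. Both contradict $G_k(M)\to0$. Thus $a_+(\bar e)-a_-(\bar e)\le\varepsilon<W$, which is impossible.
\end{proof}

\begin{proposition}\label{grad}
Let $\varepsilon$ and $K$ be as in Lemma \ref{matrix}, and let $k\ge K$. Let $u$ solve $G_k(D^2u)=0$ near $\overline{B_{2\rho}(x_0)}$. Suppose that $0<\delta\le\rho$, and that $|u(x)-u(y)|\le\varepsilon\rho^2/2$ for points of this disc with $|x-y|\le\delta$. Then
\[
u(x_0)-u(y)\le2\Big(K\delta+\frac{\varepsilon\rho^2}{\delta}\Big)|x_0-y|\qquad\text{for }|y-x_0|\le\delta .
\]
\end{proposition}

\begin{proof}
Let $\Lambda=K+\varepsilon\rho^2/\delta^2$ and $\phi(z)=\Lambda(2\delta|z|-|z|^2)$. It suffices to show that
\[
\Psi(x,y)=u(x)-\frac\varepsilon2|x-x_0|^2-u(y)-\phi(x-y)
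\]
is nonpositive on $\{|x-x_0|\le\rho,\ |x-y|\le\delta\}$. This holds on the boundary of that set and where $x=y$. Suppose that $\Psi$ has a positive maximum at $(x,y)$.

Put $\nu=(x-y)/|x-y|$ and $Z=D^2\phi(x-y)$, so that $Z\nu=-2\Lambda\nu$. For each $\kappa>0$, the theorem on sums \cite[Theorem 3.2]{CIL} gives matrices $A,B$ with $G_k(A+\varepsilon I)\ge0\ge G_k(B)$ and
\[
A[\xi]-B[\xi']\le(Z+2\kappa Z^2)[\xi-\xi']\qquad\text{for all }\xi,\xi' .
\]
Take $\kappa=1/(8\Lambda)$ and $\xi'=\xi+\alpha\nu$. The right side is then $-\Lambda\alpha^2\le-K\alpha^2$, contrary to Lemma \ref{matrix}.
\end{proof}

Letting $x_0$ vary, we obtain three consequences.
\begin{enumerate}
\item[(G1)] Every solution of \eqref{eq} is locally Lipschitz.
\item[(G2)] If $k_j\to\infty$ and solutions $v_j$ of $G_{k_j}(D^2v_j)=0$ converge locally uniformly, then on each compact subdisc they are uniformly Lipschitz for large $j$. Indeed, they are equicontinuous.
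\item[(G3)] If $W=\infty$, solutions of \eqref{eq} in $B_1$ satisfy $\|Du\|_{L^\infty(B_{1/2})}\le C(F,\osc_{B_1}u)$. Here we take $\rho=\delta=\frac18$ and $\varepsilon=1+128\osc_{B_1}u$.
\end{enumerate}

\subsection{Integral bound for the Hessian}
As in the volume bound of \cite{BSW}, we integrate the determinant by parts twice. For smooth $w$ and a smooth cutoff function $\chi$,
\begin{equation}\label{det}
\int\chi\det D^2w=-\frac12\int\big(\chi_{22}w_1^2-2\chi_{12}w_1w_2+\chi_{11}w_2^2\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{alex}]
The Lipschitz property is (G1). Suppose first that $\Sigma$ does not span the symmetric matrices. Since $\Sigma$ meets every line parallel to $I$, it is then a plane, and $F(M)=\tr(AM)$ with $A\ge0$. The equation is not one-dimensional, so $A>0$ and $u$ is smooth.

Otherwise, choose a basis $M_1,M_2,M_3\in\Sigma$ and put $M_0=0$. The matrices $M_i^k=M_i-F_k(M_i)I$ are zeros of $F_k$ and converge to $M_i$. Let $v_k$ be as in Lemma \ref{approx}. The difference of two zeros of $F_k$ is never definite, so $\det(D^2v_k-M_i^k)\le0$. By \eqref{det} and (G2), these four determinants are bounded in $L^1_{\rm loc}$, uniformly in $k$. Now
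\[
\tr\big((\operatorname{cof}M_i^k)\,D^2v_k\big)=\det D^2v_k+\det M_i^k-\det(D^2v_k-M_i^k),
\]
and the matrices $\operatorname{cof}M_i$, $i=1,2,3$, form a basis. So $D^2v_k$ is bounded in $L^1_{\rm loc}$, and $Du$ has locally bounded variation.

We apply the differentiation theorems for measures and $BV$ functions \cite[Sections 1.6, 1.7 and 6.1]{EG}. For almost every $x_0$ there is a quadratic polynomial $q$ with $q(x_0)=u(x_0)$ and
\[
|D^2(u-q)|(B_r(x_0))=o(r^2),\qquad\int_{B_r(x_0)}|D(u-q)|=o(r^3).
\]
The Poincar\'e inequality on dyadic discs and the continuity of $u$ then give $\int_{B_r(x_0)}|u-q|=o(r^4)$. In the plane, a continuous function $\phi$ with compact support satisfies $\sup|\phi|\le|\partial_1\partial_2\phi|(\re^2)$. Applying this to $u-q$ times a standard cutoff at scale $r$ finishes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec_main}

\begin{proof}[Proof of Theorem \ref{thm2}]
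The first assertion is Theorem \ref{alex}. The rest takes three steps.

\textbf{Step 1.} Suppose that $u$ is not $C^{1,1}$ in any neighborhood of $x_0$. Fix $r\in(|x_0|,1)$, and let $v_k$ be the approximations of Lemma \ref{approx} in $B_r$. There are $k_j\to\infty$ and $x_j\to x_0$ with $|D^2v_{k_j}(x_j)|\to\infty$, since otherwise a Hessian bound near $x_0$ would pass to $u$. By (G2) and Proposition \ref{blowup}, a flat segment runs from $x_0$ to $\partial B_r$.

\textbf{Step 2.} Let $r\to1$ along a sequence. We may assume that the directions $e_r$ converge to $e$ and, after reflection, that the second derivatives are $t_r=a_-(e_r)$. Each $t_r$ is a second difference quotient of $u$ with a fixed step, so $t_r$ converges to some $t$. By continuity, $u$ has second derivative $t$ on the segment from $x_0$ to $\partial B_1$ with direction $e$. Since $a_-$ is upper semicontinuous, $t\le a_-(e)$. By (P3), equality holds, so this segment is flat.

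\textbf{Step 3.} Let $F$ be locally uniformly elliptic. By (P2) and Step 2, $u$ is $C^2$ near each point that lies on no flat segment reaching $\partial B_1$.

For the converse, note that $a_-(e)$ is not attained. Indeed, let $M\in\Sigma$ and let $\nu$ be a unit vector orthogonal to $e$. Then $F(M+\nu\otimes\nu)>0$, so $M+\nu\otimes\nu-cI\in\Sigma$ for some $c>0$. Likewise $a_+(e)$ is not attained. Wherever $u$ has a second-order Taylor expansion, its Hessian lies in $\Sigma$. Such a point therefore lies on no flat segment, not even as an endpoint. So flat segments consist of singular points, and by Theorem \ref{alex} their union has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
All four conditions fail for a one-dimensional equation, so we exclude that case. Clearly (iv) implies (i), and (iii) implies (iv) by (G1) and scaling.

\emph{{\rm(i)} implies {\rm(ii)}.} Suppose that $u$ has a flat segment. We may assume that it lies in $\{x_1=0\}$ and that the second derivative is $a_-(e_2)$. The function $u+|x_1|$ is the maximum of two solutions, so it is a subsolution. Lemma \ref{subsol} gives a solution $v$ with $v-u\ge|x_1|$, with equality on $\{x_1=0\}$. So $u$ and $v$ cannot both be $C^1$.

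\emph{{\rm(ii)} implies {\rm(iii)}.} Suppose that $u_j$ are solutions in $B_1$ with Lipschitz constant at most $L$, with $u_j(0)=0$, and with $\|D^2u_j\|_{L^\infty(B_{1/2})}>j$. The last norm may be infinite. A subsequence converges uniformly to a solution $u$. By Lemma \ref{approx} and lower semicontinuity of the norm, there are $k_j\ge j$ and smooth solutions $v_j$ of $F_{k_j}(D^2v_j)=0$ in $B_{3/4}$ with
\[
|v_j-u_j|\le1/j,\qquad\sup_{B_{1/2}}|D^2v_j|>j .
\]
By (G2) and Proposition \ref{blowup}, $u$ has a flat segment.

Finally, let $F$ be locally uniformly elliptic, and suppose that (iii) holds for $C^2$ solutions. Let $u$ be any solution near $\overline{B_1}$. Approximate its boundary values uniformly by smooth functions. The corresponding solutions are $C^2$ by Proposition \ref{global} and (P2). They converge uniformly to $u$ by (P1), and they are locally uniformly Lipschitz by (G2). So their Hessians are locally uniformly bounded, and (iv) follows.
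\end{proof}

In particular, by (G1), the hypothesis of Proposition \ref{area} implies (i)--(iv).

\begin{proof}[Proof of Theorem \ref{thm1}]
At most one of $a_\pm$ is finite, so $W=\infty$. If \eqref{test} holds, Proposition \ref{sharp} gives condition (ii) of Theorem \ref{thm3}. Part (a) then follows from (G3), condition (iii), scaling and (P2).

If the integral converges, Proposition \ref{sharp} gives a solution that is not differentiable along a segment. By (G1) it is Lipschitz on a smaller disc. The last assertion of Theorem \ref{thm3} completes the proof of (b).
\end{proof}

\section*{Appendix}

\begin{lemmaA}
Let $\tilde\tau:[0,\infty)\to(0,\infty)$ be continuous and strictly decreasing to zero, and let $c_1,c_2>0$. There is a $C^2$ function $H$ on an interval $(p_*,p^*)$ with $H,H',H''>0$ and
\[
\tilde\tau(c_1/H'')=c_2H ,
\]
such that $H,H',H''\to0$ as $p\downarrow p_*$. Moreover, $p_*=-\infty$ if and only if $\int_1^\infty\sqrt{\tilde\tau(s)/s}\,ds=\infty$.
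\end{lemmaA}

\begin{proof}
For small $h>0$, put $\mu(h)=1/\tilde\tau^{-1}(h)$. This function is continuous and increasing, and it tends to zero with $h$. Let
\[
\Phi(h)=\Big(2c_1\int_0^h\mu(c_2r)\,dr\Big)^{1/2}.
\]
Solve $H'=\Phi(H)$ backwards from a small positive value, for as long as $H>0$. Then $H''=c_1\mu(c_2H)$, which is the required equation. The functions $H,H',H''$ tend to zero at the left endpoint $p_*$, and $p_*=-\infty$ exactly when $\int_0dh/\Phi(h)$ diverges. Since
\[
c_1h\,\mu(c_2h/2)\le\Phi(h)^2\le2c_1h\,\mu(c_2h),
\]
this happens exactly when $\int_0\sqrt{\tilde\tau^{-1}(h)/h}\,dh$ diverges. By Fubini's theorem,
\[
\int_0^{\tilde\tau(0)}\sqrt{\frac{\tilde\tau^{-1}(h)}h}\,dh
=\frac12\iint_{\{s>0,\ 0<h<\tilde\tau(s)\}}\frac{ds\,dh}{\sqrt{sh}}
=\int_0^\infty\sqrt{\frac{\tilde\tau(s)}s}\,ds .\qedhere
\]
\end{proof}

\end{document}
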